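\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\pr}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\gb}{\bar g}
\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\Rl}{\mathcal R}
\newcommand{\Mx}{\mathsf M}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
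\title{Weak--strong uniqueness for rough Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider weak solutions of the Einstein vacuum equations which are Dini continuous and have square integrable first derivatives, in arbitrary coordinates. We prove that such a solution is isometric to the strong solution with the same data. For smooth data this holds in all dimensions $n+1\ge4$, for as long as the smooth solution exists. For $H^s$ data, $s>2$, it holds in dimension $3+1$ for a short time. No gauge condition, symmetry or energy inequality is imposed on the weak solution.
\end{abstract}
\maketitle

\section{Introduction}

We study uniqueness in the Cauchy problem for the Einstein vacuum equations
\begin{equation}\label{eve}
\Ric_{\mu\nu}(g)=g^{\alpha\beta}R_{\alpha\mu\beta\nu}[g]+q_{\mu\nu}(g)(\pr g,\pr g)=0
\end{equation}
in dimension $d=n+1\ge4$. Here $q(g)$ is a quadratic form and
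\[
R_{\alpha\mu\beta\nu}[h]=\tfrac12\big(\pr_\mu\pr_\beta h_{\alpha\nu}+\pr_\alpha\pr_\nu h_{\mu\beta}-\pr_\alpha\pr_\beta h_{\mu\nu}-\pr_\mu\pr_\nu h_{\alpha\beta}\big).
\]
We write $x=(t,x')$, and denote by $\pr$ and $\nabla$ the spacetime and spatial gradients. The equations make sense in distributions when $g\in C^0\cap H^1_{loc}$, see \cite{GT}. This is the class in which Christodoulou \cite{Chr} formulates strong cosmic censorship. Do the equations still determine the future at such low regularity?

The existence theory reaches well below the classical threshold. For $n=3$, Klainerman and Rodnianski \cite{KR1,KR2,KR3} and Smith and Tataru \cite{ST} treat $H^s$ data with $s>2$, and the bounded $L^2$ curvature theorem \cite{KRS} controls the time of existence at $s=2$. Much less is known about uniqueness up to isometry. The classical proof puts both metrics in wave coordinates and loses a derivative \cite{HKM}. Planchon and Rodnianski removed this loss, see \cite[\S4.3]{CGP}, and Chru\'sciel \cite{Chru} extended the global theorem of \cite{CG} to integers $s>n/2+1$. In these results both metrics are $C^1$. The uniqueness statements of \cite{KR1,ST} concern only the reduced equations, for solutions with $\pr g\in L^2_tL^\infty_x$. Rougher solutions have been controlled under symmetry, see for instance \cite{LL}, or in a double null gauge with extra angular regularity \cite{LR}. For a metric which is only H\"older continuous the classical proof cannot begin, since wave equations with H\"older coefficients are in general ill posed \cite{CDS}.

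We shall work in a class only slightly smaller than $C^0\cap H^1_{loc}$. For a function $f$ on a box (a product of open intervals) and a cube $Q$ in it, with sides parallel to the axes, let $f_Q$ be the mean of $f$ and $\osc_Qf=(|Q|^{-1}\int_Q|f-f_Q|^2)^{1/2}$. Let $\omega_f(r)$ be the supremum of $\osc_Qf$ over cubes of side $r$, and set
\[
\|f\|_{\DD}=\|f\|_{L^\infty}+\int_0^1\omega_f(r)\,\frac{dr}r .
\]

\begin{definition}
A \emph{weak solution} is a Lorentzian metric which solves \eqref{eve} in distributions and satisfies
\begin{equation}\label{weak}
g\in\DD_{loc}\cap H^1_{loc}.
\end{equation}
An \emph{admissible map} is a $C^1$ local diffeomorphism $\Psi$ with $\pr\Psi\in\DD_{loc}\cap H^1_{loc}$.
\end{definition}

The norm of $\DD$ is critical for the scaling $g(x)\mapsto g(\la x)$. Condition \eqref{weak} holds for every H\"older or Dini continuous metric in $H^1_{loc}$. By Poincar\'e's inequality it also holds if $\pr g\in L^\infty_tL^p_x$, $p>n$. It therefore covers the whole subcritical range $\pr g\in L^\infty_tH^{s-1}$, $s>n/2$.

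We impose the initial condition in weak form: $g$ has the same data as $\gb$ if it remains a weak solution when continued to the past by $\gb$. When $\pr g\in C_tL^2_{loc}$, it suffices that $(g,\pr_tg)=(\gb,\pr_t\gb)$ at $t=0$.

We compare $g$ first with the rough solutions of \cite{KR1,ST}.

\medskip\noindent
\textbf{Strong Metric Hypothesis:} $\gb$ is a vacuum metric in wave coordinates on $I\times\RR^3$, where $I\ni0$ is a bounded open interval. It takes values in a compact set of Lorentzian matrices for which $dt$ is timelike, and for some $\gamma>0$
\begin{equation}\label{strong}
\pr\gb\in L^\infty_tH^{1+\gamma}_x\cap L^2_tL^\infty_x .
\end{equation}
Solutions of $\Box_{\gb}v=0$ satisfy, uniformly in $t_0\in I$,
\begin{equation}\label{str}
\|v\|_{L^q_tL^r_x}\les\|v(t_0)\|_{H^1}+\|\pr_tv(t_0)\|_{L^2},\qquad \tfrac1q+\tfrac1r=\tfrac12,\quad 2\le r<\infty .
\end{equation}

\medskip
The solutions constructed from $H^s$ data, $s>2$, have these properties. Indeed the main theorem of \cite{ST} gives \eqref{strong}, and bounds $\langle\nabla\rangle^{-\sigma}v$ in $L^2_tL^\infty_x$ by the right side of \eqref{str} for each $\sigma>0$. One then interpolates with the energy inequality, and localizes by finite speed of propagation if the data decay slowly.

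\begin{theorem}[Rough data]\label{thmA}
Let $\gb$ satisfy the strong metric hypothesis. Let $g$ be a weak solution on $I\times\RR^3$ with $g\in\DD$, $\pr g\in L^2$ and $g=\gb$ for $t<0$. Then there are $T>0$ and an injective admissible map $\Psi$, equal to the identity for $t\le0$, such that $\Psi^*g=\gb$ for $t<T$.
\end{theorem}

For smooth data the result is local in space and global in time. Let $(\bar M,\gb)$ be the maximal globally hyperbolic development of smooth vacuum data on $\Sigma$.

\begin{definition}
A \emph{weak development} of these data is a time oriented weak solution $(M,g)$, divided by a smooth spacelike hypersurface $\Sigma'$ into an open past part $M^-$ and a closed future part $M^+$, together with:
\begin{itemize}
\item a smooth isometric embedding $\Phi_0:M^-\cup\Sigma'\to\bar M$ preserving time orientation, with $\Phi_0(\Sigma')\subset\Sigma$ and $\Phi_0(M^-)\subset I^-(\Sigma)$;
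\item a smooth function $t$ with timelike gradient, increasing to the future, such that $M^+\cap\{t\le c\}$ is compact for all $c\in t(M)$.
\end{itemize}
\end{definition}

\begin{theorem}[Smooth data]\label{thmB}
For every weak development one of the following holds.
\begin{enumerate}
\item $\Phi_0$ extends to an admissible isometric embedding of $M$ in $\bar M$.
\item It so extends to $M^-\cup\{t<T\}$ for some $T$, and maps a timelike curve with endpoint on $\{t=T\}$ to a future inextendible curve of $\bar M$.
\end{enumerate}
In the second case $\bar M$ is future timelike geodesically incomplete.
\end{theorem}

Thus a weak solution cannot separate from the classical one before the latter ends. If $\bar M$ is future complete, every weak development is smooth in suitable coordinates.

Theorem \ref{thmB} rests on a stability estimate whose constant involves no derivatives of $g$. Let $\varphi\ge0$ be a smooth proper function on $\RR^n$ with $|\nabla\varphi|+|\nabla^2\varphi|\le\frac12$. Define the lenses and the initial layer by
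\[
\sigma=t-\varphi(x'),\qquad D_\tau=\{\sigma>0,\ t<\tau\},\qquad D_{in}=D_2\cap\{\sigma<\tfrac12\}.
\]

\begin{theorem}[Stability]\label{thmC}
There are $\ep,C>0$, depending only on $n$, with the following property. Let $\gb$ be a smooth metric on $\RR^d$ which is vacuum near $\overline{D_2}$. Let $g\in H^1_{loc}$ satisfy $\Ric(g)\in L^1(D_2)$, and assume $\|\gb-\eta\|_{C^2}+\|g-\eta\|_{\DD}\le\ep$, where $\eta$ is the Minkowski metric. Then there is an admissible map $\Psi$ on $\{t<1\}$, equal to the identity for $\sigma\le0$, such that $\|\Psi-\mathrm{id}\|_{C^1}\le C\ep$ and
\[
\|\Psi^*g-\gb\|^2_{H^1(D_1)}\le C\big(\|g-\gb\|^2_{H^1(D_{in})}+\|\Ric(g)\|_{L^1(D_2)}\big).
\]
\end{theorem}

The Dini condition cannot be relaxed in Theorem \ref{thmB}, see Proposition \ref{sharp}. We do not know whether uniqueness holds in all of $C^0\cap H^1$ up to isometries which are not $C^1$. Nor do we compare two solutions which are both weak.

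The proof is a relative energy argument in the spirit of Dafermos \cite{Da} and DiPerna \cite{DP}. No wave equation is solved on $g$, and the role of the energy inequality is played by the Bianchi identity of the background. The corresponding second order conservation law goes back to Taub, and its positivity on linear waves to Brill and Deser \cite{BD}; see also \cite{HW}, and \cite{GW,HL} for high frequency limits. The main difficulty is that $h=g-\gb$ solves the linearized equations only up to an $L^1$ error as large as the energy itself. We overcome it by an interpolation inequality and by a gauge which is elliptic but causal. The gauge is built from the conic inverse of the divergence of Oh and Tataru \cite{OT}, see also \cite{MT,IMOT}. For rough $\gb$ we take as background the microlocalized metric of \cite{KR3}, at a frequency determined by the size of $h$.

\section{Preliminaries}

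\subsection{Background facts}\label{back}
On a half space, $\omega_f(r)\les\omega_f(r')$ for $r\le r'\le4r$. If $Q_j\ni x$ are the successive dyadic subcubes of $Q=Q_0$, then
\begin{equation}\label{tele}
|f(x)-f_Q|\les\sum_{j\ge0}\osc_{Q_j}f .
\end{equation}
Hence $f\in\DD$ is uniformly continuous, and $f(\delta\,\cdot)\to f(0)$ in $\DD$ on bounded boxes as $\delta\to0$. The identity $2(\osc_Qf)^2=|Q|^{-2}\iint_{Q\times Q}|f(x)-f(y)|^2$ shows that $\DD$ is an algebra, stable under smooth functions, bi-Lipschitz changes of variables and even reflection. In particular, compositions and local inverses of admissible maps are admissible.

For $g\in C^0\cap H^1$, the pairing of $\Ric(g)$ with a compactly supported $\phi\in C^0\cap H^1$ is defined by one integration by parts. It is continuous in $(g,\phi)$. By mollification, therefore, the usual algebraic manipulations remain valid and $\Ric(\Psi^*g)=\Psi^*\Ric(g)$ for admissible $\Psi$. An admissible isometry $\Phi$ obeys the transformation law
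\begin{equation}\label{chris}
\pr^2\Phi=\Gamma\cdot\pr\Phi-(\bar\Gamma\circ\Phi)\cdot\pr\Phi\cdot\pr\Phi .
\end{equation}
If both metrics are smooth, it is thus smooth and determined by its $1$-jet at a point. Composing one isometry with the local inverse of another, we obtain \emph{unique continuation}: two admissible isometries with connected domain which agree on an open set coincide, provided that the source or the target is smooth.

\subsection{Set-up}
Fix a compact set $\mathfrak M$ of Lorentzian matrices for which $dt$ is timelike. In sections 2--5 constants depend only on $n$ and $\mathfrak M$, and $\ep$ is small. On the slab $\{|t|<3\}$ we are given a smooth reference metric $m$ with values in $\mathfrak M$, and metrics $g,\gb$ such that
\begin{equation}\label{setup}
\|\pr m\|_{C^1}+\|g-m\|_{\DD}+\|\gb-m\|_{\DD}\les\ep,\qquad \pr g,\pr\gb\in L^2,\qquad g=\gb\ \text{ for }t<0 .
\end{equation}
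Let $\Omega=\{t<T\}$, $0<T\le1$. A distribution on $\Omega$ is \emph{retarded} if it vanishes for $t<0$.

We denote maximal functions by $\Mx$, and by $C_*$ twice the norm of $\Mx$ on $L^2(\RR)$. A \emph{weight} is a bounded function $a(t)>0$ with $\Mx a\le C_*a$. We write
\[
\|f\|_a^2=\int_\Omega a|f|^2,\qquad \|a\|_1=\int_0^Ta\,dt .
\]
Weights belong to $A_1(\RR^d)$, so $\Mx$ and Calder\'on--Zygmund operators are bounded for $\|\cdot\|_a$, see \cite[Ch.~V]{St}. For retarded $f$ we have $|f|\les\Mx_t\pr_tf$, whence $\|f\|_a\les\|\pr_tf\|_a$.

\subsection{Causal operators}
Let $\CC=\{|x'|\le t\}$. Choose a smooth function $\kappa_0$ on the unit sphere, supported in $\CC$ and of integral one. Then $\kappa^\mu(x)=x^\mu|x|^{-d}\kappa_0(x/|x|)$ satisfies $\pr_\mu\kappa^\mu=\delta_0$. The operators $B^\mu f=\kappa^\mu*f$ act on retarded distributions, commute with derivatives, and satisfy
\[
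\pr_\mu B^\mu=1 .
\]
We also fix $\rho\in C_c^\infty(\CC\cap\{0<t<1\})$ of integral one, with vanishing moments of orders $1$ to $10$. For $\mu>0$ we denote by $S_\mu$ the convolution with $\rho_\mu=\mu^d\rho(\mu\,\cdot)$.

\begin{lemma}\label{CZ}
For retarded $f$,
\[
\|\pr Bf\|_a\les\|f\|_a,\qquad \|Bf\|_{L^\infty_tL^2_x}\les\|f\|_{L^1_tL^2_x},\qquad \|\pr Bf\|_{\DD}\les\|f\|_{\DD}.
\]
The first bound also holds on any open $D\subset\Omega$ with $D-\CC\subset D$.
\end{lemma}

\begin{proof}
The kernel $\pr\kappa$ is homogeneous of degree $-d$, smooth off the origin and supported in $\CC$. This gives the first bound and its localization. The second follows from $\int|\kappa(t,x')|dx'\les1$.

For the third we argue as in \cite{Pe}. Reflect $f$ evenly across $t=T$ and cut off $\kappa$ outside $|x|\le2$. This does not change $u=\pr Bf$ on $\Omega$, and the truncated operator annihilates constants. Given a cube $Q$ of side $r$, split $f-f_{2Q}$ into its parts inside and outside $2Q$. The $L^2$ bound for the first part and the smoothness of the kernel for the second give
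\[
\osc_Qu\les\sum_{j\ge1}2^{-j}\omega_f(2^jr).
\]
Integrate against $dr/r$ over $(0,1)$. The means of $u$ on unit cubes are $O(\|f\|_{L^\infty})$, so \eqref{tele} bounds $\|u\|_{L^\infty}$.
\end{proof}

\section{Causal gauge condition}

For a $1$-form $Y$ and a symmetric tensor $h$, both retarded, define
\[
(\LL Y)_{\mu\nu}=\pr_\mu Y_\nu+\pr_\nu Y_\mu,\qquad (Kh)_\nu=B^\alpha h_{\alpha\nu}-\tfrac12\pr_\nu B^\alpha B^\beta h_{\alpha\beta},\qquad \PP=1-\LL K .
\]
From $\pr_\mu B^\mu=1$ we find
\begin{equation}\label{KL}
K\LL=1,\qquad \PP\LL=0,\qquad (\PP h)_{\mu\nu}=-2B^\alpha B^\beta R_{\alpha\mu\beta\nu}[h].
\end{equation}
The operators $\pr K$ and $\PP$ are polynomials in the $\pr_\alpha B^\beta$. Their kernels are thus homogeneous of degree $-d$, smooth off the origin and supported in $\CC$. Our gauge condition is $Kh=0$, which implies $\PP h=h$.

\begin{proposition}\label{gauge}
Assume \eqref{setup}, and that $g=\gb$ outside a closed set $\mathcal F\subset\{t\ge0\}$ with $\mathcal F+\CC\subset\mathcal F$. There is an injective admissible map $\Psi=\mathrm{id}+X$ on $\Omega$ such that $X\in H^2(\Omega)$ and $h=\Psi^*g-\gb$ are supported in $\mathcal F$, $\|\pr X\|_{\DD}\les\ep$, and
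\begin{equation}\label{hyph}
h\in H^1(\Omega),\qquad \|h\|_{\DD}\les\ep,\qquad Kh=0 .
\end{equation}
\end{proposition}

\begin{proof}
With $Y_\mu=m_{\mu\nu}X^\nu$ we have $h=\LL Y+\NN(Y)$, where schematically
\begin{equation}\label{NN}
\NN(Y)=g\circ\Psi-\gb+(g\circ\Psi-m)\cdot\pr X+(g\circ\Psi)\cdot\pr X\cdot\pr X+\pr m\cdot X .
\end{equation}
By \eqref{KL}, $Kh=0$ is equivalent to $Y=-K\NN(Y)$. Let $\mathcal Y$ be the set of $Y$ supported in $\mathcal F$ with $\|\pr Y\|_{\DD}\le C_1\ep$ and $\|\pr^2Y\|_{L^2}\le C_2$. When $C_1\ep$ is small the corresponding maps $\Psi$ are bi-Lipschitz, $\NN(Y)$ is supported in $\mathcal F$, and
\[
\|\NN(Y)\|_{\DD}\les\ep+C_1^2\ep^2,\qquad \|\pr\NN(Y)\|_{L^2}\les\|\pr g\|_{L^2}+\|\pr\gb\|_{L^2}+C_1C_2\ep .
\]
By Lemma \ref{CZ}, $-K\NN$ maps $\mathcal Y$ to itself if $C_1$ is a large constant, $\ep$ is small, and $C_2$ is large depending on $g,\gb$.

The set $\mathcal Y$ is convex, and compact for locally uniform convergence on $\overline\Omega$. On $\mathcal Y$ this convergence is equivalent to convergence in $L^2_{loc}$, and also in $H^1_{loc}$. If $Y_j\to Y$, then $\NN(Y_j)\to\NN(Y)$ in $L^2_{loc}$, so $-K\NN$ is continuous. The Schauder--Tychonoff theorem gives a fixed point.
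\end{proof}

\section{The algebraic structure of $G^{00}$}

We write the Einstein tensor in the form
\begin{equation}\label{Gdiv}
G^{\mu\nu}(g)=\pr_\alpha\big(U^{\alpha\mu\nu}(g)\cdot\pr g\big)+\QQ^{\mu\nu}(g)(\pr g,\pr g),\qquad U^{000}=0 .
\end{equation}
The last condition can be arranged because of the Gauss equation
\begin{equation}\label{gauss}
2G^{00}=-g^{00}\big(\mathrm{Scal}+(\tr\mathrm{II})^2-|\mathrm{II}|^2\big),
\end{equation}
where $\mathrm{Scal}$ and $\mathrm{II}$ are the scalar curvature and second fundamental form of the time slices. All second derivatives in \eqref{gauss} are spatial.

\begin{definition}
The \emph{relative energy} of $h$ is
\[
e_m[h](t)=-2\int_{\RR^n}\sqrt{|m|}\,\QQ^{00}(m)(\pr h,\pr h)\,dx' .
\]
We also set $\Rl_{\mu\nu}=m^{\alpha\beta}R_{\alpha\mu\beta\nu}[h]$ and $V=(B^\alpha\Rl_{\mu\nu})$.
\end{definition}

The relative energy is not positive. We show that its negative part is controlled by $V$, and then that $V$ is small.

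\subsection{Structure of the relative energy}

\begin{lemma}\label{pos}
Let $m$ be constant and $h\in H^1(\Omega)$ retarded. Then, with $c>0$,
\[
c\|\pr\PP h\|_a^2\le\int_0^Ta\,e_m[h]\,dt+C\|\pr h\|_a\|V\|_a .
\]
\end{lemma}

\begin{proof}
A linear change of coordinates preserving the time foliation reduces us to $m=\eta$. It changes the cone $\CC$, but preserves $\pr_\mu B^\mu=1$, \eqref{KL} and the bounds for $\pr B$. Note that $\|V\|_a\les\|\pr h\|_a$.

Let $k_{ij}=\frac12(\pr_0h_{ij}-\pr_ih_{0j}-\pr_jh_{0i})$, and let $\Pi$ be the spatial multiplier with symbol $\delta_{ij}-\xi_i\xi_j/|\xi|^2$. Set $h^\perp=\Pi(h_{ij})\Pi$ and $k^\perp=\Pi k\Pi$.

\emph{Step 1.} The components of $R[h]$ are
\[
R_{likj}[h]=R_{likj}[h^\perp],\quad R_{lij0}=\pr_l(\Pi k)_{ij}-\pr_i(\Pi k)_{lj},\quad R_{0i0j}=R_{lilj}-\Rl_{ij}.
\]
Since $\pr\PP h=-2\pr B(BR[h])$, Lemma \ref{CZ} gives
\begin{equation}\label{s1}
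\|\pr\PP h\|_a\les\|\Pi k\|_a+\|\nabla h^\perp\|_a+\|V\|_a .
\end{equation}

\emph{Step 2.} The tensor $E=\Rl-\frac12\eta\tr_\eta\Rl$ satisfies $\pr_\nu E^{\nu\mu}=0$. Hence
\[
E^{0\mu}=\pr_iB^iE^{0\mu}+B^0\pr_0E^{0\mu}=\pr_i\big(B^iE^{0\mu}-B^0E^{i\mu}\big)
\]
is a sum of \emph{spatial} derivatives of components of $V$. On the other hand $2E^{00}=-\Delta\tr h^\perp$ and $\pr_iE^{0i}=\Delta\tr k^\perp$. Thus on almost every slice
\begin{equation}\label{s2}
\|\nabla\tr h^\perp\|_{L^2_x}+\|\tr k^\perp\|_{L^2_x}\les\|V\|_{L^2_x}.
\end{equation}

\emph{Step 3.} For $h\in C_c^\infty$, \eqref{Gdiv} shows that $e_\eta[h]$ is the coefficient of $s^2$ in $-2\int G^{00}(\eta+sh)\,dx'$. For the metric $\eta+sh$ we have $\mathrm{II}=sk+O(s^2)$, $\mathrm{Scal}=-s\Delta\tr h^\perp+O(s^2)$, and the second variation formula
\[
\int\mathrm{Scal}\sqrt{\det g_{ij}}\,dx'=-\frac{s^2}4\int\big(|\nabla h^\perp|^2-|\nabla\tr h^\perp|^2\big)dx'+O(s^3).
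\]
Also $-g^{00}/\sqrt{\det g_{ij}}=1+s\ell+O(s^2)$, where $\ell=h_{00}-\frac12h_{ii}$. From \eqref{gauss},
\[
e_\eta[h]=\int\Big(|k|^2-(\tr k)^2+\tfrac14|\nabla h^\perp|^2-\tfrac14|\nabla\tr h^\perp|^2-\nabla\ell\cdot\nabla\tr h^\perp\Big)dx' .
\]
This extends to $h\in H^1$ by density. In Fourier variables $\tr k=k(\hat\xi,\hat\xi)+\tr k^\perp$, with $\hat\xi=\xi/|\xi|$. Therefore $|k|^2-|\tr k|^2\ge|\Pi k|^2-C|k||\tr k^\perp|$, and \eqref{s2} yields
\[
\|\Pi k\|_{L^2_x}^2+\tfrac14\|\nabla h^\perp\|_{L^2_x}^2\le e_\eta[h]+C\|\pr h\|_{L^2_x}\|V\|_{L^2_x}.
\]
Integrate against $a$ and use \eqref{s1}.
\end{proof}

\subsection{Estimate for $V$}
The next lemma trades an $L^1$ error for the Dini norm. Its proof adapts the pointwise method of Hedberg \cite{He}.

\begin{lemma}\label{interp}
Let $m$ be constant, $h\in\DD\cap H^1$, and $\Rl=f_0+f_1+\pr f_2$, with $h$ and the $f_i$ retarded. Then
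\[
\|V\|_a^2\les\|h\|_{\DD}\int_\Omega a|f_0|+\|a\|_1\|f_1\|^2_{L^1_tL^2_x}+\|f_2\|_a^2 .
\]
\end{lemma}

\begin{proof}
We have $V=\pr u$ schematically, where $u=\pr Bh$ is retarded and $\|u\|_{\DD}\les\|h\|_{\DD}$. Hence for every $r>0$
\[
|S_{1/r}V|\les\frac{\omega_u(2r)}r\les\alpha(r):=\int_r^\infty\frac{\omega_u(s)}{s^2}\,ds .
\]
Since $u$ is supported in a slab, $\omega_u(s)\le s^{-1/2}\|u\|_{L^\infty}$ for $s\ge1$. Thus $\int_0^\infty\alpha\,dr\les\|h\|_{\DD}$.

Let $V'=B(f_1+\pr f_2)$. As the first moments of $\rho$ vanish, the kernel of $(1-S_{1/r})B$ is $O(|y|^{1-d}\min(1,r^2|y|^{-2}))$. Consequently, for almost every $x$ and all $r$,
\[
|V(x)|\les\alpha(r)+\beta(r,x)+\Mx V'(x),\qquad \beta(r,x)=\int\frac{\min(1,r^2|y|^{-2})}{|y|^{d-1}}\,|f_0(x-y)|\,dy .
\]
The function $\alpha$ decreases to $0$, while $\beta$ increases from $0$ and $\beta(r/2,x)\ge\beta(r,x)/4$. Either $\inf_r(\alpha+\beta)=0$, or $\alpha=\beta$ at some $r_0$, and then $\alpha\beta\ge\alpha(r_0)^2/4$ on $[r_0/2,r_0]$. In both cases
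\[
|V(x)|^2\les\int_0^\infty\alpha(r)\beta(r,x)\frac{dr}r+(\Mx V'(x))^2 .
\]
Finally $\int_\Omega a\,\beta(r,\cdot)\les r\int(\Mx a)|f_0|\les r\int a|f_0|$, and $V'$ is estimated by Lemma \ref{CZ}.
\end{proof}

\begin{proposition}\label{coer}
Let $m$ be as in \eqref{setup}, let $h$ satisfy \eqref{hyph}, and let $\Rl=f_0+f_1+\pr f_2$, with $h$ and the $f_i$ retarded. Then
\[
\|\pr h\|_a^2\les\Big|\int_0^Ta\,e_m[h]\,dt\Big|+\ep\int_\Omega a|f_0|+\|a\|_1\|f_1\|^2_{L^1_tL^2_x}+\|f_2\|_a^2 .
\]
\end{proposition}

\begin{proof}
Take a partition $\sum\chi_j(x')^2=1$ at scale $\ep^{-1/2}$, and constants $m_j\in\mathfrak M$ with $|m-m_j|\les\ep^{1/2}$ on $\operatorname{supp}\chi_j$. Let $1_j$ be the indicator of the unit neighborhood of $\operatorname{supp}\chi_j$. The kernel of $[\PP,\chi_j]$ is $O(\ep^{1/2}|x-y|^{1-d})$, and $\PP h=h$. Hence
\[
\|\pr\PP(\chi_jh)-\chi_j\pr h\|_a\les\ep^{1/2}\|1_j\pr h\|_a .
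\]
Comparing integrands, $\sum_j\int a\,e_{m_j}[\chi_jh]=\int a\,e_m[h]+O(\ep^{1/2}\|\pr h\|_a^2)$. Moreover
\[
m_j^{\alpha\beta}R_{\alpha\cdot\beta\cdot}[\chi_jh]=\chi_jf_0+\chi_jf_1+\pr f_{2,j},\qquad \|f_{2,j}\|_a\les\|1_jf_2\|_a+\ep^{1/2}\|1_j\pr h\|_a ,
\]
where each undifferentiated remainder $u$ has been written as $\pr_t\int_0^tu$. Apply Lemmas \ref{pos} and \ref{interp} to $\chi_jh$ and sum, using $\sum_j\|\chi_jf_1\|^2_{L^1L^2}\le\|f_1\|^2_{L^1L^2}$. The terms $O(\ep^{1/2}\|\pr h\|_a^2)$ are absorbed on the left.
\end{proof}

\section{The relative energy identity}\label{secE}

In this section $g=\gb+h$, where $h$ is retarded and satisfies \eqref{hyph}. Subtracting the expressions \eqref{eve} for $g$ and $\gb$, and writing the second order terms in divergence form, we obtain
\begin{equation}\label{diff}
\begin{gathered}
\Rl=\Ric(g)-\Ric(\gb)+f_0+f_1+\pr f_2,\qquad |f_0|\les|\pr h|^2,\\
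|f_1|\les(\ep+|\pr\gb|)|\pr h|+|\pr\gb|^2|h|,\qquad |f_2|\les\ep|\pr h|+|\pr\gb||h| .
\end{gathered}
\end{equation}

It remains to control $e_m[h]$. Let $H\in W^{2,\infty}$ be a background metric with $|H-m|\les\ep$, $b:=\gb-H\in H^1$, and $G(H)\in L^2(\operatorname{supp}h)$. Set
\[
y=|h|+|b|,\qquad z=|\pr h|+|\pr b|+|\pr H|y .
\]
We expand \eqref{Gdiv} about $H$, for both $g=H+b+h$ and $\gb=H+b$, and subtract. This gives
\begin{equation}\label{taylor}
G(g)-G(\gb)=DG(H)h+\pr_\alpha N^\alpha+N .
\end{equation}
The remainders $N^\alpha,N$ are supported in $\operatorname{supp}h$, and
\begin{gather*}
(N^0)^{00}=0,\qquad |N^\alpha|\les yz,\qquad |N|\les z^2,\\
|N-\QQ(m)(\pr h,\pr h)|\les(\ep|\pr h|+|\pr b|+|\pr H|y)z .
\end{gather*}
For a function $v$, consider the symmetrized covariant derivative of $v\,dt$, as a density:
\[
(\phi_v)_{\mu\nu}=\sqrt{|H|}\,\big(\pr_{(\mu}v\,\delta^0_{\nu)}-v\,\Gamma^0_{\mu\nu}(H)\big).
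\]
Let $\dot\phi_v$ be its derivative with respect to $H$ in the direction $h$, so that $|\dot\phi_v|\les|\pr v||h|+|v|z$. Define
\[
\EE(v)=\int_\Omega\big(N\cdot\phi_v-N^\alpha\cdot\pr_\alpha\phi_v-G(H)\cdot\dot\phi_v\big).
\]
Since $(N^0)^{00}=0$, this expression does not contain $\pr_t^2v$.

\begin{lemma}\label{energy}
Let $a$ be a weight, $w(t)=-\int_t^Ta$, and let $\theta$ be a smooth function bounded in $C^2$. If $G(g)-G(\gb)$ is integrable near $\operatorname{supp}\theta$, then
\begin{equation}\label{E1}
\EE(\theta w)=\int_\Omega\big(G(g)-G(\gb)\big)\cdot\phi_{\theta w}.
\end{equation}
Moreover, with integrals on the right taken over $\operatorname{supp}h$,
\begin{equation}\label{E2}
\begin{split}
\Big|\int_0^Ta\,e_m[h]\,dt+2\EE(w)\Big|\les{}&\int a\big(\ep|\pr h|+|\pr b|+|\pr H|y\big)z+\int a|G(H)||h|\\
&+\|a\|_1\int\big(|\pr H|z+|\pr^2H|y+|G(H)|\big)z .
\end{split}
\end{equation}
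\end{lemma}

\begin{proof}
Let $v\in C_c^\infty(\Omega)$. For smooth $H$ the Bianchi identity reads $\int G(H)\cdot\phi_v=0$. Differentiating with respect to $H$ gives
\[
\langle DG(H)h,\phi_v\rangle=-\int G(H)\cdot\dot\phi_v .
\]
This is linear in $h$, and extends by density to $h\in H^1$ and $H\in W^{2,\infty}$. By \eqref{taylor}, $\langle G(g)-G(\gb),\phi_v\rangle=\EE(v)$.

Now take $v=\theta\,w_j(t)\chi(x'/j)$, where $\chi$ is a cutoff equal to $1$ near $0$, $w_j\in C_c^\infty(-1,T)$, and $w_j'\to a$ boundedly almost everywhere on $(0,T)$. As $w_j''$ does not appear, dominated convergence gives \eqref{E1}.

In $\EE(w)$ the principal term is $\int a\sqrt{|m|}\,\QQ^{00}(m)(\pr h,\pr h)=-\frac12\int a\,e_m[h]$. The bounds for $N$, $N^\alpha$ and $\dot\phi_w$, together with $|w|\le\|a\|_1$, give \eqref{E2}.
\end{proof}

\section{Estimates for smooth backgrounds}

\begin{proof}[Proof of Theorem \ref{thmC}]
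Take $m=\eta$ and $T=1$. We cut off both metrics far from $D_2$, so that $\pr g,\pr\gb\in L^2$. Put $\delta_0=\|g-\gb\|_{H^1(D_{in})}$ and $\delta_1=\|\Ric(g)\|_{L^1(D_2)}$. Let $h_0=\chi(\sigma)(g-\gb)$, where $\chi=0$ for $\sigma\le0$ and $\chi=1$ for $\sigma\ge\frac18$. Proposition \ref{gauge}, applied to $\gb+h_0$ with $\mathcal F=\{\sigma\ge0\}$, produces $\Psi=\mathrm{id}+X$ and $h$.

\emph{Step 1: the initial layer.} Let $D'=\Omega\cap\{\sigma<\frac13\}$, so that $D'-\CC\subset D'$. From \eqref{NN},
\[
|\pr\NN|\les|\pr h_0|\circ\Psi+\ep(|X|+|\pr X|+|\pr^2X|).
\]
We use the equation $Y=-K\NN(Y)$, Lemma \ref{CZ} on $D'$, and Poincar\'e's inequality in $t$. This gives
\begin{equation}\label{layer}
\|X\|_{H^2(D')}+\|h\|_{H^1(D')}\les\delta_0 .
\end{equation}

\emph{Step 2: the energy.} We apply section \ref{secE} to $\gb+h$, with $H=\gb$, $b=0$, $a=1$. Then $G(H)=0$ on $\operatorname{supp}h$, and the right side of \eqref{E2} is $O(\ep\|\pr h\|^2_{L^2})$. Let $\theta=\theta(\sigma)$ equal $1$ for $\sigma\le\frac14$ and $0$ for $\sigma\ge\frac13$. By \eqref{layer} and the definition of $\EE$, we have $|\EE(\theta w)|\les\delta_0^2$. For $\sigma>\frac15$ we have $\gb+h=\Psi^*g$, so \eqref{E1} gives $|\EE((1-\theta)w)|\les\delta_1$. Hence
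\[
\Big|\int_0^1e_\eta[h]\,dt\Big|\les\delta_0^2+\delta_1+\ep\|\pr h\|_{L^2}^2 .
\]

\emph{Step 3: conclusion.} By \eqref{layer}, $\theta\Rl=f_1'+\pr f_2'$ with $f_1',f_2'=O(\delta_0)$ in $L^2$. For $(1-\theta)\Rl$ we use \eqref{diff}, and include the Ricci term in $f_0$. Proposition \ref{coer} gives $\|\pr h\|^2_{L^2}\les\delta_0^2+\delta_1+\ep\|\pr h\|^2_{L^2}$, and the last term is absorbed. Finally $\Psi^*g-\gb-h=\Psi^*((1-\chi)(g-\gb))$ is $O(\delta_0)$ in $H^1(D_1)$, again by \eqref{layer}.
\end{proof}

\begin{corollary}\label{local}
Let $\gb$ be a smooth vacuum metric and $g$ a weak solution near $0\in\RR^d$. Assume that they agree on the past side of a spacelike $C^1$ hypersurface through $0$. Then $\Psi^*g=\gb$ near $0$, for an admissible $\Psi$ which is the identity on the past side.
\end{corollary}

\begin{proof}
We may assume that $\gb(0)=\eta$ and that the hypersurface is tangent to $\{x^0=0\}$. Under blow up at $0$, on every bounded set, $\gb\to\eta$ in $C^2$, $g\to\eta$ in $\DD$, and the hypersurface tends to $\{x^0=0\}$ in $C^1$.

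Fix $\varphi=\ep'\langle x'\rangle$ with $\ep'\ll\ep$, and define a new coordinate $t$ by $x^0=t-\varphi(x')-\frac34$. Our point then lies in $D_1$. After a sufficiently large blow up and a cutoff away from $D_2$, Theorem \ref{thmC} applies with $\delta_0=\delta_1=0$. Thus $\Psi^*g=\gb$ on $D_1$. By \eqref{layer}, $\Psi$ is the identity on $D'$, hence on the past side by unique continuation.
\end{proof}

\section{Estimates for rough backgrounds}

We now prove Theorem \ref{thmA}. We may assume $\gamma<\frac12$. Let $\mathfrak M$ be a compact neighborhood of the range of $\gb$, and $m$ a mollification of $\gb(0,\cdot)$ at a small scale. After a fixed rescaling, \eqref{setup} holds and $[-3,3]\subset I$. Proposition \ref{gauge} gives $\Psi$ and $h$ on $\{t<1\}$, and $\gb+h$ is a weak solution. The conditions \eqref{hyph} persist on $\Omega=\{t<T\}$ for all $T\le1$. We must show that $h=0$ on $\Omega$ when $T$ is small.

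In this section implicit constants may depend on $\gb$, but not on $T$ or on the parameters $\la,\mu,\delta$ below. Set
\[
\nu(t)=1+\|\pr\gb(t)\|_{L^\infty}\in L^2(-3,3),\qquad W=|\pr^2\gb|+|\pr\gb|^2,\qquad p=\frac3\gamma,\quad \frac1{p_*}=\frac12-\frac1p .
\]
By the reduced equations, every second derivative of $\gb$ has the form $\nabla v_1+v_2$, with $v_1=F(\gb)\pr\gb$ and $v_2=F(\gb)\pr\gb\,\pr\gb$ for various smooth $F$. By \eqref{strong} and the standard product estimates, on almost every slice
\begin{equation}\label{v12}
\|v_1\|_{H^{1+\gamma}}\les1,\qquad \|v_1\|_{L^\infty}+\|v_2\|_{H^{1+\gamma}}\les\nu,\qquad \|W\|_{L^2\cap L^{p_*}}\les1 .
\end{equation}
We shall also use the bound
\begin{equation}\label{lip}
|\gb(x)-\gb(y)|\les|x-y|\,\Mx\nu(y^0).
\end{equation}

\subsection{The Ricci defect}
For $\la\ge1$ let $P=P_{<\la}$ be a smooth spatial frequency cutoff, equal to $1$ for $|\xi|\le\la$ and to $0$ for $|\xi|\ge2\la$. We take $H=P\gb$ and $b=\gb-H$. From \eqref{v12},
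\begin{equation}\label{Hb}
\begin{gathered}
\la\|b\|_{L^2_x}+\|\pr b\|_{L^2_x}\les\la^{-1-\gamma},\qquad \|\pr H\|_{L^6_x}+\|\pr^2H\|_{L^{p_*}_x}\les1,\\
\|\pr H\|_{L^\infty_x}+\la^{-1}\|\pr^2H\|_{L^\infty_x}\les\nu .
\end{gathered}
\end{equation}

\begin{lemma}\label{defect}
$\|G(H)(t)\|_{L^2_x}\les\la^{-1-\gamma}\nu(t)$.
\end{lemma}

\begin{proof}
Following \cite{KR3}, we subtract $P\Ric(\gb)=0$. With $q_g=q(g)(\pr g,\pr g)$,
\[
\Ric(H)=(H^{-1}-\gb^{-1})R[H]+(q_H-q_{\gb})+(1-P)q_{\gb}+[\gb^{-1},P]R[\gb].
\]
The first three terms are estimated by \eqref{v12} and \eqref{Hb}. So is $[f,P]v_2=(1-P)(fv_2)-f(1-P)v_2$, where $f=\gb^{-1}$. For $[f,P]\nabla v_1$, split $v_1=v'+v''$ with $v'=P_{<\la/8}v_1$. Integration by parts in the kernel gives $\|[f,P]\nabla v''\|_{L^2}\les\|\nabla f\|_{L^\infty}\|v''\|_{L^2}$. Finally
\[
[f,P]\nabla v'=(1-P)\big((f-P_{<\la/8}f)\nabla v'\big)
\]
has $L^2$ norm $O(\la^{-2-\gamma}\cdot\la\nu)$.
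\end{proof}

\subsection{Choice of the frequency}
Let $\zeta_\la(t)=\frac\la2e^{-\la|t|}$. For functions restricted to $0<t<T$ define
\[
\tn f^2=\big\|\zeta_\la*\|f(\cdot)\|^2_{L^2_x}\big\|_{L^2(\RR)},\qquad A=\tn{\pr h}.
\]
Then $\|f\|_{L^2}\les\tn f\le\min(\la^{1/4}\|f\|_{L^2},\|f\|_{L^4_tL^2_x})$. Let $\delta>0$ be small, and take $T$ so small that $\|\pr h\|_{L^2(\Omega)}<\delta$. Suppose that $h\ne0$ on $\Omega$. By continuity there is $\la\ge1$ such that
\begin{equation}\label{choice}
\la^{1+1/p}A=\delta,\qquad\text{and hence}\qquad \la^{-1-\gamma}\le A/\delta .
\end{equation}

We split $h=h_{lo}+h_{hi}$, where $h_{lo}=S_\la^2h$. Integration along segments with direction in $\CC$ gives
\begin{equation}\label{hi}
\|h_{hi}(t)\|_{L^2_x}^2\les\Big(\int_{t-2/\la}^t\|\pr h\|_{L^2_x}\Big)^2\les\la^{-2}\big(\zeta_\la*\|\pr h\|^2_{L^2_x}\big)(t).
\end{equation}
In particular $\|h_{hi}\|_{L^4_tL^2_x}\les A/\la$.

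\subsection{Estimates for the low frequencies}
Let $\mathfrak g^{\alpha\beta}=\sqrt{|\gb|}\,\gb^{\alpha\beta}$. By the wave coordinate condition,
\[
\Box u:=\mathfrak g^{\alpha\beta}\pr_\alpha\pr_\beta u=\pr_\alpha(\mathfrak g^{\alpha\beta}\pr_\beta u)=\pr_\alpha\pr_\beta(\mathfrak g^{\alpha\beta}u).
\]

\begin{lemma}\label{inh}
Let $u\in H^2(\Omega)$ be retarded, with $\Box u=F_1+F_2$, and let $\mu\ge1$. Then
\[
\mu^{-1/p}\|S_\mu u\|_{L^2_tL^\infty_x}\les\|F_1\|_{L^1_tL^2_x}+\mu\|F_2\|_{L^2_tL^1_x}+\mu^{-1/2}\|F_2\|_{L^2_tL^2_x}.
\]
\end{lemma}

\begin{proof}
We use \eqref{str} with $r=6p$, so that $q>2$. Write Duhamel's formula as $u(t)=\int_0^t\mathcal U(t,s)(F_1+F_2)(s)\,ds$. The contribution of $F_1$ is bounded by \eqref{str} and Bernstein's inequality.

Consider $v(t)=\int_0^T\mathcal U(t,s)F_2(s)\,ds$, which solves $\Box v=0$ for $|t|<3$. Since $\Box$ is symmetric, $\mathcal U(t,s)^*=-\mathcal U(s,t)$. The dual of \eqref{str} therefore gives $\|v\|_{L^\infty L^2}\les\|F_2\|_{L^{q'}L^{r'}}$. Moreover
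\[
\Box S_\mu v(x)=\int\big(\mathfrak g^{\alpha\beta}(x)-\mathfrak g^{\alpha\beta}(y)\big)\pr_\alpha\pr_\beta\rho_\mu(x-y)\,v(y)\,dy .
\]
By \eqref{lip} this is $O(\mu\|v\|_{L^\infty L^2})$ in $L^2(\{|t|<2\})$. The data of $S_\mu v$ at $t=-1$ obey the same bound in $H^1\times L^2$. Hence $\|S_\mu v\|_{L^qL^r}\les\mu\|F_2\|_{L^{q'}L^{r'}}$, and likewise for $\mu^{-1}\nabla S_\mu v$. By Sobolev embedding and interpolation,
\[
\|S_\mu v\|_{L^qL^\infty}\les\mu^{1+3/r}\|F_2\|_{L^{q'}L^{r'}}\les\mu^{1+6/r}\big(\|F_2\|_{L^2L^1}+\mu^{-3/2}\|F_2\|_{L^2L^2}\big).
\]
As $q'<q$, the Christ--Kiselev lemma \cite{CK} gives the same bound when the integral is restricted to $s<t-1/\mu$. On that range the kernels defining $S_\mu v$ and $S_\mu u$ coincide. For $t-1/\mu<s<t$ we use $\|\mathcal U(t',s)\|_{L^2\to L^2}\les|t'-s|$ and Bernstein's inequality. This contributes $O(\mu^{-1/2}\|F_2\|_{L^2L^2})$.
\end{proof}

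\begin{proposition}\label{low}
If $\delta$ and $T$ are small, then $\|h_{lo}\|_{L^2_tL^p_x}\les A$.
\end{proposition}

\begin{proof}
Let $\mu$ range over the numbers $2^{-j}\la\ge1$, $j\ge1$. Put $u_\mu=(S_{2\mu}-S_\mu)h$ and $h_\mu=(S_{2\mu}+S_\mu)u_\mu$. Then $h_{lo}-\sum h_\mu=S^2_{\mu_0}h$ for some $\mu_0\in[1,2)$, and this is $O(A)$ in $L^2_t(L^2_x\cap L^\infty_x)$. Set
\[
\Theta=A+\max_\mu\mu^{-1/p}\|h_\mu\|_{L^2L^\infty}<\infty .
\]
Interpolation with $\|h_\mu\|_{L^2}\les A/\mu$ gives $\|h_\mu\|_{L^2L^p}\les\mu^{-1/p}\Theta$. Hence
\[
\|h_{lo}\|_{L^2L^p}\les\Theta,\qquad \|h_{lo}\|_{L^2L^\infty}\les\la^{1/p}\Theta .
\]

We next derive a wave equation for $u_\mu$. For a constant symmetric $c^{\alpha\beta}$, the tensor $c^{\alpha\beta}(2R_{\alpha\cdot\beta\cdot}[h]+\pr_\alpha\pr_\beta h)$ lies in the range of $\LL$. Since $\PP\LL=0$ and $\PP h=h$,
\[
c^{\alpha\beta}\pr_\alpha\pr_\beta u_\mu=Z_\mu\big(c^{\alpha\beta}R_{\alpha\cdot\beta\cdot}[h]\big),\qquad Z_\mu=-2(S_{2\mu}-S_\mu)\PP .
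\]
By the moment conditions, the kernel of $Z_\mu$ satisfies
\[
|Z_\mu|+(\mu^{-1}+|x|)|\pr Z_\mu|\les\psi_\mu:=\mu^4\langle\mu x\rangle^{-10}.
\]
At the point $x$ we take $c=\gb^{-1}(x)$. By \eqref{lip} and one integration by parts, the commutator $[\gb^{-1},Z_\mu]R[h]$ is bounded by $\psi_\mu*(\Mx\nu\,|\pr h|)$. As both metrics are vacuum,
\[
\gb^{\alpha\beta}R_{\alpha\cdot\beta\cdot}[h]=\pr\,O(|h||\pr h|)+O\big(|\pr h|^2+\nu|\pr h|+W|h|\big).
\]
Thus $\Box u_\mu=F_1+F_2$ with $|F_i|\les\psi_\mu*J_i$, where
\[
J_1=\Mx\nu\,|\pr h|+W|h_{lo}|+\la|h_{lo}||\pr h|,\qquad J_2=|\pr h|^2+W|h_{hi}|+\la^2|h_{hi}|^2 .
\]
By \eqref{v12} and \eqref{choice}, $\|F_1\|_{L^1L^2}\les A+(T^{1/2}+\delta)\Theta$.

Next, $\|\psi_\mu(t)\|_{L^1_x}+\mu^{-3/2}\|\psi_\mu(t)\|_{L^2_x}\les\tilde\psi(t):=\mu\langle\mu t\rangle^{-2}$, and $\tilde\psi\les\tilde\psi*\zeta_\la$ because $\mu\le\la$. Using \eqref{hi} and \eqref{choice},
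\[
\|F_2\|_{L^2L^1}+\mu^{-3/2}\|F_2\|_{L^2L^2}\les A^2+A/\la\les A/\mu .
\]
Lemma \ref{inh} now gives $\Theta\les A+(T^{1/2}+\delta)\Theta$, so $\Theta\les A$.
\end{proof}

\subsection{Estimates for the error terms}
We fix $\delta$ as in Proposition \ref{low}. From now on constants may depend on it. By duality there is $a_0\ge0$ with $\|a_0\|_{L^2}=1$ and $A^2=\int_\Omega(\zeta_\la*a_0)|\pr h|^2$. Rubio de Francia's construction gives a weight
\[
a=\zeta_\la*\sum_{j\ge0}C_*^{-j}\Mx^ja_0 ,
\]
which satisfies
\[
\|a\|_{L^2}\le2,\qquad \|a\|_1\le2T^{1/2},\qquad \|f\|_a^2\le2\tn f^2,\qquad A\le\|\pr h\|_a .
\]

By \eqref{Hb} and \eqref{choice}, $\tn{\pr b}+\tn y\les T^{1/4}A$ and $\tn{\nabla y}\les A$. Also $\pr H,\pr\gb\in L^\infty L^6$ and $\|y\|^2_{L^3_x}\les\|y\|_{L^2_x}\|\nabla y\|_{L^2_x}$. For small $T$ we conclude that
\begin{equation}\label{small}
\tn{\,|\pr b|+(|\pr H|+|\pr\gb|)y\,}\les T^{1/8}A,\qquad \tn z\le2A .
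\end{equation}

Since both metrics are vacuum, $\EE(w)=0$. We estimate the right side of \eqref{E2}. The first integral is at most $(C_0\ep+CT^{1/8})A^2$, where $C_0$ depends only on $\mathfrak M$. By Lemma \ref{defect}, $\|G(H)\|_{L^2}\les A$. Together with $\|h\|_{L^\infty L^2}\les T^{1/2}A$, this gives
\[
\int a|G(H)||h|\les T^{1/2}A^2,\qquad \int|G(H)|z\les A^2 .
\]
Sobolev's inequality on time intervals of length $1/\la$ and \eqref{Hb} give $\|\pr H(t)\|_{L^\infty}\les(\zeta_\la*\nu)(t)$. Hence $\int|\pr H|z^2\les\tn z^2\les A^2$.

For the remaining term we use $y\le|h_{lo}|+|b|+|h_{hi}|$. By \eqref{Hb} and Proposition \ref{low},
\[
\int|\pr^2H|(|h_{lo}|+|b|)z\les\big(\|h_{lo}\|_{L^2L^p}+\la\|b\|_{L^\infty L^2}\big)\|z\|_{L^2}\les A^2 .
\]
By \eqref{hi} and the inequality $\zeta_\la\le2\zeta_\la*\zeta_\la$,
\[
\int|\pr^2H||h_{hi}|z\les\|\nu\|_{L^2}\Big(\int\big(\zeta_\la*\|\pr h\|^2_{L^2_x}\big)\|z\|^2_{L^2_x}\,dt\Big)^{1/2}\les A\tn z\les A^2 .
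\]
Altogether $|\int a\,e_m[h]\,dt|\le(C_0\ep+CT^{1/8})A^2$.

Finally, in \eqref{diff} we have $\int a|f_0|\le C_0A^2$, $\|f_1\|_{L^1L^2}\les A$ and $\|f_2\|_a\le(C_0\ep+CT^{1/8})A$, by \eqref{small}. Proposition \ref{coer} yields
\[
A^2\le\|\pr h\|_a^2\le(C_0\ep+CT^{1/8})A^2 ,
\]
with a larger $C_0$ which still depends only on $\mathfrak M$. For small $\ep$ and $T$ this contradicts $A>0$. Theorem \ref{thmA} is proved. \qed

\section{Continuation of the isometry}

We prove Theorem \ref{thmB} by the scheme of \cite{CG}. The new point is the regularity of the isometry at the boundary of its domain. This needs an argument, since H\"older extensions of a spacetime need not be locally unique \cite{Sb}. We use an idea of John \cite{Jo}.

\emph{Step 1: the maximal domain.} Choose a smooth timelike field $Z$ on $M$ with $Zt=1$. By compactness, each past directed integral curve starting in $M^+$ enters $M^-$. Call an open set $O\supset M^-$ a past set if it is invariant under the backward flow. Every component of a past set meets $M^-$, and past sets are closed under unions and finite intersections. By unique continuation there is a largest past set $O$ on which $\Phi_0$ extends to an admissible isometry $\Phi$.

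Suppose $O\ne M$. Then $t$ attains its minimum $T$ on $M\setminus O$, at a point $x_*$. Corollary \ref{local} shows that $x_*\notin\Sigma'$. We claim that the image of the integral curve ending at $x_*$ lies in no compact set, and so is inextendible. Assume the contrary.

Take coordinates centered at $x_*$, with $x^0=t-T$ and $Z=\pr_0$. Let $\Lambda=\|d\Phi\|$, measured with a Riemannian metric on $\bar M$. If $\bar t$ is a smooth temporal function on $\bar M$, then $\Lambda\approx\pr_0(\bar t\circ\Phi)$ along the curve, because $d\Phi$ is an isometry and $Z$ is timelike. So $\Lambda$ is integrable along the curve. We can therefore choose $x_1=(-r,0)$ with both $r$ and $r\Lambda(x_1)$ arbitrarily small. Below, $\Lambda=\Lambda(x_1)$.

\emph{Step 2: boosted normal coordinates.} For $|z|\le c/\Lambda$ define $\Xi(z)=\exp_{\Phi(x_1)}(d\Phi_{x_1}z)$ and $\tilde g=\Xi^*\gb$. We claim that
\begin{equation}\label{boost}
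\tilde g(0)=g(x_1),\qquad |\pr\tilde g|\les\Lambda .
\end{equation}
Take normal coordinates $v$ at $\Phi(x_1)$ based on a bounded orthonormal frame. Let $\vartheta$ be the radially parallel coframe, $\varpi$ its connection form and $\mathbf R$ its curvature. Cartan's equations give
\[
\varpi_v(u)=\int_0^1s\,\mathbf R_{sv}(v,u)\,ds,\qquad \vartheta_v(u)=u+\int_0^1s\,\varpi_{sv}(u)v\,ds .
\]
Thus $\vartheta_v(u)=u+\mathsf T_v(v\wedge u)v$, where $\mathsf T_v$ is a linear map from bivectors to the Lorentz algebra, uniformly smooth in $v$. Up to a bounded change of basis, $d\Phi_{x_1}$ is a Lorentz matrix $L$, with singular values comparable to $\Lambda,1,\dots,1,\Lambda^{-1}$. So $L^{\pm1}$ acts on bivectors, and on the Lorentz algebra, with norm $O(\Lambda)$. It follows that $L^{-1}\vartheta_{Lv}L-1$ is $O(\Lambda^2|v|^2)$, with derivative $O(\Lambda^2|v|)$. This proves \eqref{boost}.

\emph{Step 3: regularity up to the boundary.} Write $\tilde\Phi=\Xi^{-1}\circ\Phi=x-x_1+X$ near $x_1$, so that $X$ and $\pr X$ vanish at $x_1$. Let $Q_s$ be the cube with center $x_1$ and side $2s\le2r$. Suppose that $\tilde\Phi$ is defined on $Q_s$ and that $|\pr X|\le\ep_1$ there, for a small constant $\ep_1$. Expand $g=\tilde\Phi^*\tilde g$ as in \eqref{NN}, with $Y=g(x_1)X$. By Korn's inequality and \eqref{boost}, on each cube $Q\subset Q_s$ of side $l$,
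\[
\osc_Q\pr X\les\osc_Q\LL Y\les\osc_Qg+\Lambda l+(\ep_1+\Lambda r)\osc_Q\pr X .
\]
Hence $\osc_Q\pr X\les\omega_g(l)+\Lambda l$. By \eqref{tele},
\[
|\pr X|\les\int_0^{4r}\omega_g(l)\frac{dl}l+\Lambda r\qquad\text{on }Q_s ,
\]
which gives $|\pr X|\le\ep_1/2$ for a suitable $x_1$. Also $|\tilde\Phi|\les r\ll c/\Lambda$. By continuity in $s$ these bounds hold on $Q_r$, whose top face is centered at $x_*$. Thus $\pr\tilde\Phi\in\DD(Q_r)$, and $\pr\tilde\Phi\in H^1(Q_r)$ by \eqref{chris}.

For small $x^0>0$ set $\tilde\Phi(x)=4\tilde\Phi(-x^0/2,x')-3\tilde\Phi(-x^0,x')$. This extension is admissible near $x_*$. The weak solution $\tilde\Phi_*g$ equals $\tilde g$ on the past side of the spacelike $C^1$ hypersurface $\tilde\Phi(\{x^0=0\})$. With $\Psi$ given by Corollary \ref{local}, the isometry $\Xi\circ\Psi^{-1}\circ\tilde\Phi$ extends $\Phi|_{\{t<T\}}$ to a flow box around $x_*$. This contradicts the maximality of $O$ and proves the claim.

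\emph{Step 4: injectivity and incompleteness.} Put $T=\infty$ if $O=M$. Let $x\in M^+$ with $t(x)<T$. A past inextendible timelike curve from $\Phi(x)$ lifts to a timelike curve from $x$. Until it reaches $\Sigma'$, the lift stays in the compact set $M^+\cap\{t\le t(x)\}\subset O$, and so can be continued. It must reach $\Sigma'$, since the original curve leaves every compact set.

That curve meets $\Sigma$ exactly once, lifts are unique, and $\Phi_0$ is injective. Hence $\Phi$ is injective on $M^+\cap\{t<T\}$ and maps this set into $J^+(\Sigma)$. So $\Phi$ is an embedding of $M^-\cup\{t<T\}$.

Finally let $T<\infty$, and let $x$ range over the part in $M^+$ of the curve ending at $x_*$. Join $\Sigma$ to $\Phi(x)$ by a maximizing normal geodesic. These geodesics lift to timelike curves in the compact set $M^+\cap\{t\le T\}$. They therefore have bounded length and start in a compact subset of $\Sigma$. If $\bar M$ were future timelike complete, their endpoints would stay in a compact set, contrary to the claim. Theorem \ref{thmB} is proved. \qed

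\medskip
We end by showing that the Dini condition is sharp. The example is a logarithmic spiral of the type known from \cite{Jo,CH}.

\begin{proposition}\label{sharp}
Let $\omega$ be a concave modulus of continuity with $\int_0^1\omega(r)\,dr/r=\infty$. There is a vacuum metric $g\in H^1_{loc}(\RR^d)$ with modulus of continuity $O(\omega)$, uniformly close to $\eta$ and equal to $\eta$ for $|x|\ge1$, which admits no $C^1$ isometry into Minkowski space near $0$.
\end{proposition}

\begin{proof}
Let $\chi\ge0$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $\beta(r)=\ep\sum_{j\ge0}\omega(2^{-j})\chi(2^jr)$. Let $J$ generate a spatial rotation, and set $\Phi(x)=e^{\beta(|x|)J}x$ and $g=\Phi^*\eta$. Then
\[
|g-\eta|+|x||\pr g|\les\ep\,\omega(|x|),
\]
which gives the stated regularity. The metric is flat away from $0$. It is vacuum across $0$, because $\chi(2^j|x|)\to0$ in $H^1$ and boundedly almost everywhere. On a punctured ball, any $C^1$ isometry into Minkowski space is $\Phi$ followed by a Poincar\'e transformation. But $\beta(r)\to\infty$ as $r\to0$, so $\Phi$ is not differentiable at $0$.
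\end{proof}

\end{document}
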